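\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\tG}{\widetilde{\mathcal G}}
\newcommand{\tV}{\widetilde V}
\newcommand{\eps}{\varepsilon}
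\newcommand{\vp}{\varphi}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{The dielectric constant of classical Coulomb gases in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We consider classical Coulomb gases in $\R^d$, $d\ge2$, made of ions with integer charges of both signs and possibly of polar molecules. The particles may have any stable finite-range interaction, for instance hard cores. We show that every ergodic Gibbs state has an inverse dielectric tensor, defined through the fluctuations of the dipole moment of a large box. For $d\ge3$ we prove that this tensor vanishes at all temperatures and activities, so that no such gas has a dielectric phase. For $d=2$ we prove the Nelson--Kosterlitz inequality, which forces the tensor to vanish for all $\beta\le8\pi$. In both cases we deduce the Stillinger--Lovett lower bound $S(k)\ge(1-o(1))|k|^2/\beta$ for the charge structure factor, the screening of the whole Coulomb energy of slowly varying test charges, and the presence of a Gaussian summand with the full free field variance in smooth linear statistics. We assume no smallness, charge symmetry or decay of correlations.
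\end{abstract}

\section{Introduction}

In dimension $d\ge2$, a classical Coulomb gas at inverse temperature $\beta>0$ is formally described by the measure
\begin{equation}\label{eq:formal}
\mathcal Z^{-1}\exp\Big(-\frac\beta2\int|E|^2-U(\omega)\Big)\pi(\mathrm d\omega),\qquad \dv E=\rho_\omega .
\end{equation}
Here $\pi$ is a Poisson process, $\rho_\omega$ is the charge density of the configuration $\omega$, the electric field $E$ is a gradient, and $U$ is a short-range energy. For $d=2$ the pair potential in these units is $-\frac1{2\pi}\log|x|$.

If $U=0$ and there are two species of charge $\pm1$ with equal activities, then \eqref{eq:formal} is equivalent to the massless sine-Gordon model. In the plane, the ultraviolet problem for that model is governed by a sequence of collapse points accumulating at the Kosterlitz--Thouless point $\beta=8\pi$. In finite volume it was solved for $\beta<6\pi$ in \cite{BW}, and for $\beta<8\pi$ and a broad class of logarithmic covariances in \cite{BRV}. Vihko \cite{Vi} treats the logarithmic model in every dimension. That paper asks how much of the planar picture survives for log-gases when $d\ge3$, and points out that its methods do not reach the physical case of the Coulomb gas in $d=3$.

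We address the large-distance side of this question for the Coulomb gas itself. There the predictions are classical. For $d=2$ the gas should be a conductor up to the Kosterlitz--Thouless transition \cite{KT}, and the dielectric constant of an insulating phase should never exceed $\beta/8\pi$ \cite{NK}. For $d\ge3$ there should be no insulating phase at any temperature \cite{Ko}. We prove these statements for general continuum gases, which in general have no positive sine-Gordon representation and may be liquids or crystals.

We now define the model. A particle is a pair $(x,a)$, where $x$ is its position and the mark $a$ (species, orientation, and so on) lies in a compact metric space $\cA$. The activity is a finite measure $z$ on $\cA$, and $\pi$ is the Poisson process of intensity $\mathrm dx\,z(\mathrm da)$. Throughout the article we assume the following.
\begin{itemize}
\item[(A1)] Each mark carries a charge density $\varrho_a\in C_c^\infty(B(0,\frac12))$ which depends continuously on $a$, and its charge $q_a=\int\varrho_a$ is an integer. We put $\rho_\omega=\sum_{(x,a)\in\omega}\varrho_a(\cdot-x)$.
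\item[(A2)] The values of $q_a$ that have positive $z$-measure include both signs and have greatest common divisor $1$.
\item[(A3)] $U(\omega)=\sum_{\gamma\subset\omega,\,|\gamma|\ge2}u(\gamma)$, where $u$ is measurable and translation invariant, takes values in $\R\cup\{+\infty\}$, and vanishes if $\gamma$ has diameter greater than $1$. Moreover, $U(\omega)\ge-C_U|\omega|$ for finite configurations in $\R^d$ and in all large tori.
\end{itemize}
On the torus $\T_L=(\R/L\Z)^d$, formula \eqref{eq:formal} restricted to neutral configurations defines a probability measure, which we denote by $\P_L$.

\begin{remark}
The class contains charged hard spheres with arbitrary radii and valences, as well as ions in a polar solvent. Indeed, by Newton's theorem a point charge may be spread radially inside its hard core. On the torus this changes the activities by factors that converge as $L\to\infty$, and our proofs are unaffected by such a dependence on $L$. If the elementary charge is $q$ instead of $1$, then $\beta$ should be read as $\beta q^2$ in Theorem~\ref{thm:B}.
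\end{remark}

\subsection{Main results}\label{sec:main}

We first need the infinite-volume states. Write $F=F^\parallel+F^\perp$ for the orthogonal decomposition of a square integrable vector field into a gradient and a divergence-free field. For an open box $\Lambda$, let $\Lambda^\circ$ be the set of points at distance greater than $1$ from its complement, and let $\omega^\Lambda$ consist of the particles in $\Lambda^\circ$. Their number, charge density, total charge and dipole moment are
\[
N_\Lambda=|\omega^\Lambda|,\qquad\rho^\Lambda=\rho_{\omega^\Lambda},\qquad Q_\Lambda=\int\rho^\Lambda,\qquad D_\Lambda=\int x\,\rho^\Lambda(x)\dd x .
\]
For $\varrho\in C_c^\infty(\Lambda)$ put $\cN_\Lambda\varrho=\1_\Lambda\nabla v$, where $v$ solves $\Delta v=\varrho-|\Lambda|^{-1}\int\varrho$ in $\Lambda$ with Neumann boundary conditions.

Consider pairs $(\omega,E)$ in which $E$ is a smooth gradient field with $\dv E=\rho_\omega$ and no term of $U(\omega)$ is infinite. The kernel $\Gamma_\Lambda$ replaces $\omega^\Lambda$ by a configuration $\xi$ with law proportional to
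\begin{equation}\label{eq:DLR}
\1_{\{\int\rho_\xi=Q_\Lambda\}}\exp\Big(-\beta\langle E,F_\xi\rangle-\frac\beta2\|F_\xi^\parallel\|^2-U(\xi|\omega)\Big)\pi_{\Lambda^\circ}(\mathrm d\xi),\qquad F_\xi=\cN_\Lambda(\rho_\xi-\rho^\Lambda),
\end{equation}
and it replaces $E$ by $E+F_\xi^\parallel$. Here $U(\xi|\omega)$ is the sum of $u(\gamma)$ over the sets $\gamma\subset\xi\cup(\omega\setminus\omega^\Lambda)$ that meet $\xi$. The first two terms in the exponent are $-\beta$ times the change in Coulomb energy, so these are the usual DLR kernels at fixed total charge. A \emph{Gibbs state} is a translation invariant law of $(\omega,E)$, with finite particle density and $\E|E(0)|^2<\infty$, which every $\Gamma_\Lambda$ leaves invariant. Proposition~\ref{prop:limit} shows that the measures $\P_L$ have limit points, that these are Gibbs states, and that the ergodic components of a Gibbs state are Gibbs states.

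Next we define the dielectric tensor. Let $W$ be an independent centered Gaussian vector field with $\E[W(F)^2]=\beta^{-1}\|F^\perp\|^2$, and set
\[
\cE=E+W .
\]
Let $\cT_\Lambda$ be the space of square integrable fields which vanish outside $\Lambda$ and are divergence-free in $\R^d$. Put $\cE^\Lambda=\cE-\cN_\Lambda\rho^\Lambda$, and let $\cG_\Lambda$ be the $\sigma$-algebra generated by
\begin{equation}\label{eq:generators}
\omega\setminus\omega^\Lambda,\qquad Q_\Lambda,\qquad \cE^\Lambda(\psi)\quad\text{for $\psi\in L^2$ of bounded support with $\psi\perp\cT_\Lambda$}.
\end{equation}
Informally, $\cG_\Lambda$ fixes everything outside the box and the flux through its walls. Define
\[
V_\Lambda=\Cov(D_\Lambda\,|\,\cG_\Lambda).
\]
Thus $\beta V_\Lambda$ is the polarizability of the box, that is, the linear response of its dipole moment to a uniform applied field.

\begin{maintheorem}[Existence of the dielectric tensor]\label{thm:A}
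Let $d\ge2$. For every ergodic Gibbs state there is a deterministic symmetric matrix $\Upsilon$, with eigenvalues in $[0,1)$, such that
\[
\beta V_\Lambda/|\Lambda|\longrightarrow\Id-\Upsilon\quad\text{in }L^1
\]
as the shortest side of $\Lambda$ tends to infinity. Moreover, $\beta\,\E V_\Lambda\le|\Lambda|(\Id-\Upsilon)$ for every box.
\end{maintheorem}

We call $\Upsilon$ the \emph{inverse dielectric tensor}. The name comes from macroscopic electrostatics. In a medium with dielectric constant $\epsilon$ and with fixed flux through the walls, a uniform polarization $p$ costs $\frac12|p|^2(1+\frac1{\epsilon-1})$ per unit volume, which corresponds to $\Upsilon=\epsilon^{-1}\Id$. A conductor has $\Upsilon=0$.

\begin{maintheorem}[Absence of a dielectric phase and the Nelson--Kosterlitz inequality]\label{thm:B}
Consider any ergodic Gibbs state.
\begin{enumerate}
\item If $d\ge3$, then $\Upsilon=0$.
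\item If $d=2$, then $\beta\tr\Upsilon\ge8\pi\rank\Upsilon$. In particular, $\Upsilon=0$ whenever $\beta\le8\pi$. If $\Upsilon=\epsilon^{-1}\Id$, then either $\epsilon=\infty$ or $\epsilon\le\beta/8\pi$.
\end{enumerate}
\end{maintheorem}

The last result concerns the periodic gas, and its statement involves neither Gibbs states nor $W$. For a smooth non-constant function $\vp$ on $\T_L$ put
\[
X(\vp)=\int\vp\,\rho_\omega,\qquad \cD(\vp)=\int|\nabla\vp|^2,\qquad \cR(\vp)=\int\sup_{|y-x|\le1}\big(|\nabla\vp(y)|^3+|\nabla^2\vp(y)|^2\big)\dd x .
\]
We call a sequence of functions $\vp_n$ on $\T_{L_n}$, $L_n\to\infty$, \emph{slowly varying} if $\cR(\vp_n)=o(\cD(\vp_n))$. In vacuum, the external charge $-\Delta\vp$ has Coulomb energy $\frac12\cD(\vp)$. Inside the gas, its free energy is
\[
\mathcal F_L(\vp)=\tfrac12\cD(\vp)-\beta^{-1}\log\E_L\,e^{-\beta X(\vp)} .
\]

\begin{maintheorem}[Screening]\label{thm:C}
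Let $d\ge3$ and $\beta>0$, or $d=2$ and $0<\beta\le8\pi$. For every slowly varying sequence the following statements hold.
\begin{enumerate}
\item $\liminf_n\Var_{L_n}(X(\vp_n))/\cD(\vp_n)\ge1/\beta$. In particular, the structure factor $S_L(k)=L^{-d}\,\E_L|\int e^{ik\cdot x}\rho_\omega(x)\dd x|^2$ satisfies
\begin{equation}\label{eq:SL}
\liminf_{n\to\infty}\ \beta\,S_{L_n}(k_n)/|k_n|^2\ge1
\end{equation}
for all non-zero $k_n\in\frac{2\pi}{L_n}\Z^d$ with $k_n\to0$.
\item $\limsup_n\mathcal F_{L_n}(\vp_n)/\cD(\vp_n)\le0$.
\item If $\cD(\vp_n)\to1$, then every limit in law of a subsequence of $X(\vp_n)$ is the law of $G+Y$, where $G$ is a centered Gaussian of variance $1/\beta$ and $Y$ is independent of $G$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
Examples of slowly varying sequences are long plane waves, and the dilations $r^{1-d/2}\vp(\cdot/r)$ of a fixed test function on any mesoscopic or macroscopic scale $r\to\infty$. For $d=2$, another example is the potential of two smeared test charges $\pm\theta$ at distance $r\to\infty$. Part 2 then bounds their free energy from above by $o(\log r)$ for every real $\theta$, so fractional charges are not logarithmically confined.
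\end{remark}

\begin{remark}
The Stillinger--Lovett sum rule \cite{SL} asserts that the ratio in \eqref{eq:SL} tends to $1$, whereas in a dielectric its limit is $1-1/\epsilon$. We do not prove the upper bound, and it should not be expected in this generality: Aqua and Fisher \cite{AF} found the rule to be violated at the critical point of a solvable model of an asymmetric electrolyte. The exact statement which holds without exception is $\Upsilon=0$. If $U=0$ and the marks come in pairs $\pm\varrho_a$ with equal activities, then the sine-Gordon representation gives $\E_Le^{X(\vp)}\le e^{\cD(\vp)/2\beta}$ \cite{FP}. In that case parts 1 and 2 are equalities and $Y=0$.
\end{remark}

\subsection{Strategy of the proofs, what is new, and the plan of the article}

Adding $W$ to the electric field makes the gas local, in the sense that disjoint boxes become conditionally independent. This is shown in Section~\ref{sec:local}, together with a formula for the probability of inserting a pair of charges. In Section~\ref{sec:tensor} we deduce that $\E V_\Lambda$ is superadditive, and a comparison with $W$ bounds it by $|\Lambda|/\beta$. This gives Theorem~\ref{thm:A}.

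Convergence of a superadditive quantity means that its additivity defect is small. Here the defect is the variance of an explicit observable $\Delta_R$ attached to a large box $R$, and therefore $\Delta_R=o(|R|^{1/2})$. On the other hand, inserting opposite unit charges at $x$ and $y$ changes $\Delta_R$ by approximately $\Upsilon(y-x)$. If $\Upsilon\ne0$, the observable thus detects widely separated pairs, and such pairs must be rare. In Section~\ref{sec:proofs} we compare this with their cost. The main points are the following.
\begin{itemize}
\item For $d\ge3$, a unit of flux can be carried over a distance $r$ with bounded energy inside a tube of volume $r^2$. This is exactly the volume at which $\Delta_R$ sees the pair, and a contradiction follows at once.
\item For $d=2$, the energy is logarithmic and has to be compensated by entropy. We place the charges on a Cantor set and use $\Delta_R$ at every scale to read off most digits of their positions. Different insertions then give essentially different states, and their probabilities can be added. This makes the energy--entropy argument of \cite{KT} rigorous, with the renormalized coupling $\beta\Upsilon$ in place of $\beta$.
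\item Once $\Upsilon=0$ is known, Theorem~\ref{thm:C} is a statement about sums of conditionally independent bounded variables.
\end{itemize}
Appendix~\ref{app:limit} contains the compactness argument for the thermodynamic limit.

\subsection{Earlier results}

Debye screening in three dimensions was proved in the dilute, weakly coupled regime by Brydges \cite{Br}, Brydges and Federbush \cite{BF} and Imbrie \cite{Im}. Yang \cite{Ya} treated the planar gas at high temperature. These results give exponential decay of correlations, which is much stronger than our conclusions where it applies; see the review \cite{BM}. Outside such regimes, the Stillinger--Lovett rule has been derived from assumptions on the decay of correlations \cite{MG,Ma}. The use of dipole fluctuations of a finite sample to recognize a conductor is studied in \cite{CPR}. Gases of dipoles do not screen \cite{FSdip}, so some assumption like (A2) is necessary. We know of no earlier theorem that excludes a dielectric phase at all temperatures and densities for gases with hard cores or asymmetric charges.

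In two dimensions, Fr\"ohlich and Spencer \cite{FS} proved that the lattice gas has a dielectric phase. For particular regularizations this phase is known to exist for every $\beta>8\pi$ at small activity \cite{MK,DH}, and Falco \cite{Fa} constructed the transition line. The constant $8\pi$ in Theorem~\ref{thm:B} matches these results. Lammers \cite{La} proved a universal gap in the possible effective temperatures for a class of height functions, which is a relative of the Nelson--Kosterlitz inequality. D'Alimonte and Lammers \cite{DL} obtained Debye screening for the lattice gas in the disordered phase of the Villain model. A mass gap for the continuum sine-Gordon theory at $\beta=8\pi$ is the subject of the recent preprint \cite{Bh}. The last three works concern charge-symmetric models with correlation inequalities.

For the one-component plasma, Gaussian fluctuations are known in the plane at every temperature \cite{LS,BBNY}, and \cite{Se} treats higher dimensions under additional hypotheses. These proofs move the charges relative to a fixed background, a tool which is not available for a gas with charges of both signs. DLR equations for the planar one-component plasma are established in \cite{Le}.

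Two ideas that we use are borrowed. The auxiliary transverse field comes from the local simulation algorithm of Maggs and Rossetto \cite{MR}. In the form of the Villain coupling, it was used by Garban and Sep\'ulveda \cite{GS} to bound the fluctuations of the planar lattice gas from below. The principle that a small additivity defect controls fluctuations is familiar from quantitative homogenization \cite{AKM}.

\subsection{Notation}

Boxes are open and parallel to the axes, and $x_\Lambda$ is the center of $\Lambda$. For vector fields, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2$. For matrices, $\|\cdot\|$ is the operator norm. All $\sigma$-algebras are completed. We fix a smooth radial probability density $\eta$ supported in the unit ball and write $\eta_s=s^{-d}\eta(\cdot/s)$.

The proofs involve auxiliary parameters $\ell,K,M$, and one further parameter, $r$ or $n$, which tends to infinity first. Constants $C,c_0$ may depend on the model and the Gibbs state, but on none of these parameters. Constants $C_*,c_*$ and the notation $O_*(\cdot)$ may in addition depend on $\ell,K,M$.

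\section{The local electric field}\label{sec:local}

\subsection{Conditional laws in a box}

Everything in this subsection holds both for a Gibbs state and for $\P_L$. On the torus, $F^\parallel$ and $F^\perp$ are the periodic projections, constant fields count as divergence-free, and the invariance of $\P_L$ under $\Gamma_\Lambda$ is immediate from \eqref{eq:formal}.

\begin{lemma}\label{lem:local}
Given $\cG_\Lambda$, the restriction of $\cE$ to $\cT_\Lambda$ is a white noise of variance $1/\beta$. It is conditionally independent of $\omega^\Lambda$, whose conditional law is proportional to
\begin{equation}\label{eq:local}
\1_{\{\int\rho_\xi=Q_\Lambda\}}\exp\Big(-\beta\,\cE^\Lambda(\cN_\Lambda\rho_\xi)-\frac\beta2\|\cN_\Lambda\rho_\xi\|^2-U(\xi|\omega)\Big)\pi_{\Lambda^\circ}(\mathrm d\xi).
\end{equation}
\end{lemma}

\begin{proof}
Write $\xi=\omega^\Lambda$ and $n_\xi=\cN_\Lambda\rho_\xi$. Put $E^0=E-n_\xi^\parallel$ and $W^0=W-n_\xi^\perp$, so that $\cE^\Lambda=E^0+W^0$. The kernel $\Gamma_\Lambda$ preserves $(\omega\setminus\omega^\Lambda,Q_\Lambda,E^0)$ and depends only on this triple. Given the triple, \eqref{eq:DLR} shows that $\xi$ has the weight
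\[
\exp\big(-\beta\langle E^0,n_\xi\rangle-\tfrac\beta2\|n_\xi^\parallel\|^2-U(\xi|\omega)\big)
\]
among the configurations of charge $Q_\Lambda$. Given also $\xi$, the Cameron--Martin theorem shows that $W^0$ has density $\exp(-\beta W^0(n_\xi)-\frac\beta2\|n_\xi^\perp\|^2)$ with respect to the law of $W$. The product of these two factors is the exponential in \eqref{eq:local}.

Under the law of $W$, the restriction to $\cT_\Lambda$ is a white noise independent of the restriction to $\cT_\Lambda^\perp$. It does not enter the product, because $n_\xi\perp\cT_\Lambda$. Finally $\cE=W^0$ on $\cT_\Lambda$, since $E^0$ and $n_\xi$ both annihilate this space.
\end{proof}

A \emph{modification in $\Lambda$} changes $\omega^\Lambda$, and adds to $\cE$ a square integrable field which vanishes outside $\Lambda$ and whose divergence is the change of $\rho_\omega$. Modifications in $\Lambda$ preserve the data \eqref{eq:generators}, and so does resampling the noise on $\cT_\Lambda$. If $\Lambda\subset\Lambda'$, a modification in $\Lambda$ is one in $\Lambda'$, and $\cT_\Lambda\subset\cT_{\Lambda'}$. Hence
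\[
\cG_{\Lambda'}\subset\cG_\Lambda\qquad\text{for }\Lambda\subset\Lambda' .
\]
The resampling in Lemma~\ref{lem:local} reads and changes $(\omega,\cE)$ only inside $\Lambda$. Thus, for a finite family $\cC$ of disjoint boxes, the resamplings commute, and their product is the conditional expectation given $\cG_\cC=\bigcap_{c\in\cC}\cG_c$. In other words, \emph{given $\cG_\cC$, the pairs $(\omega^c,\cE|_{\cT_c})$, $c\in\cC$, are independent and have the laws described in Lemma~\ref{lem:local}.}

Let $A_\Lambda=\int_\Lambda\cE\in\R^d$. Any compactly supported field satisfies $\int F=-\int x\dv F$, so
\begin{equation}\label{eq:intN}
\int\cN_\Lambda\varrho=-\int(x-x_\Lambda)\varrho(x)\dd x .
\end{equation}
It follows that $A_\Lambda+D_\Lambda=\int_\Lambda\cE^\Lambda+Q_\Lambda x_\Lambda$ is $\cG_\Lambda$-measurable. Therefore
\begin{equation}\label{eq:m}
V_\Lambda=\Cov(A_\Lambda|\cG_\Lambda),\qquad m_\Lambda:=\E[A_\Lambda|\cG_\Lambda]=A_\Lambda+D_\Lambda-\E[D_\Lambda|\cG_\Lambda].
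\end{equation}

\begin{remark}[Choice of versions]\label{rem:versions}
We will evaluate these quantities on individual states. By even reflection, $\cN_\Lambda\varrho$ is smooth up to $\partial\Lambda$, so mollifying it at scale $2^{-j}$ makes an error $O(2^{-j/2})$ in $L^2$. We may therefore define $A_\Lambda$ and the distribution $h_\Lambda\colon\varrho\mapsto\cE(\cN_\Lambda\varrho)$ as the almost sure limits of the same objects for $\cE*\eta_{2^{-j}}$. Since $-\Delta h_\Lambda=\rho_\omega$ in $\Lambda$, the distribution $h_\Lambda$ is a smooth function.

Conditional moments are always computed from \eqref{eq:local}, so they are explicit functions of $(\omega\cap\Lambda,A_\Lambda,h_\Lambda)$. On the null set where the relevant normalization is not finite and positive, we use the point mass at the current configuration. Adding a smooth field $F$ to $\cE$ adds exactly $\int_\Lambda F$ to $A_\Lambda$ and $\langle F,\cN_\Lambda\,\cdot\,\rangle$ to $h_\Lambda$.
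\end{remark}

\subsection{Insertion of a pair of charges}

From here to the end of Section~\ref{sec:d2}, we fix an ergodic Gibbs state $\P$.

By (A2), for each $\sigma=\pm1$ there is a finite list of charges of positive activity with sum $\sigma$. Choose a cube $B=[-b,b]^d$ large enough to contain one unit cube for each entry of the lists, at distance greater than $1$ from each other and from $\partial B$. Let $\cK_\sigma$ be the set of configurations in $B$ which consist of exactly one particle for each entry of the list for $\sigma$, with the prescribed charge and in the prescribed unit cube. We call them \emph{clusters}. Adding a cluster to an empty translate of $B$ does not change $U$.

For $\zeta\in\cK_\sigma$, the function $\rho_\zeta-\sigma\eta$ has integral zero. The Poincar\'e lemma with compact supports gives smooth fields $f_\zeta$, supported in the interior of $B$, such that $\dv f_\zeta=\rho_\zeta-\sigma\eta$. They can be taken measurable in $\zeta$, with all derivatives bounded uniformly in $\zeta$. For a constant $b'$ put
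\[
H_x=\Big\{\omega\cap(x+B)=\emptyset,\ \ \sup_\zeta|\cE(f_\zeta(\cdot-x))|\le b'\Big\}.
\]

\begin{lemma}\label{lem:vacancy}
If $b'$ is large enough, then $p:=\P(H_x)>0$. Moreover, $\E V_\Lambda$ is positive definite for some box $\Lambda$.
\end{lemma}

\begin{proof}
The mean charge density vanishes, because $\rho_\omega$ is the divergence of a stationary integrable field. By the ergodic theorem, $Q_\Lambda/|\Lambda|\to0$ in probability along large centered cubes. So for some $\Lambda$, with positive probability, $\Lambda^\circ$ contains $B$ and $|Q_\Lambda|+2$ further disjoint translates of $B$.

On this event, consider the configurations which have one cluster in each of these further translates, total charge $Q_\Lambda$, and no other particle. They have positive weight in \eqref{eq:local}. They leave $B$ empty, and the supremum in $H_0$ is almost surely finite, so the first claim follows. They also contain a charged particle with an absolutely continuous position. Hence $e\cdot D_\Lambda$ is not conditionally constant for any $e\ne0$.
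\end{proof}

We fix such a $b'$. The following consequence of the Cauchy--Schwarz inequality will provide two empty cubes at once. If $Z_1,\dots,Z_m$ take values in $[0,1]$, have mean $p$, and $m\ge2/p$, then $\sum_{i\ne j}\E Z_iZ_j\ge m^2p^2-mp$, and so
\begin{equation}\label{eq:recurrence}
\E Z_iZ_j\ge p^2/2\qquad\text{for some }i\neq j .
\end{equation}

Suppose that $x+B$ and $y+B$ are disjoint, and let $F$ be a smooth compactly supported field with
\begin{equation}\label{eq:F}
\dv F=\eta(\cdot-x)-\eta(\cdot-y),\qquad\|F\|_\infty\le C .
\end{equation}
For $\tau=(\sigma,\zeta,\zeta')$ with $\zeta\in\cK_\sigma$ and $\zeta'\in\cK_{-\sigma}$, let $T_\tau$ be the map which adds the particles $x+\zeta$ and $y+\zeta'$ to $\omega$, and adds the field
\[
F_\tau=\sigma F+f_\zeta(\cdot-x)+f_{\zeta'}(\cdot-y)
\]
to $\cE$. For an event $G\subset H_x\cap H_y$, let $T^\sigma G$ be the union of the sets $T_\tau G$ over $\zeta$ and $\zeta'$. This is an event, since $\zeta$, $\zeta'$ and the preimage can be read off from the image.

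\begin{lemma}\label{lem:insertion}
Under \eqref{eq:F} there is a constant $c_0>0$ such that
\[
\P(T^+G)+\P(T^-G)\ge c_0\,e^{-\frac\beta2\|F\|^2}\,\E\big[\1_G\cosh(\beta\cE(F))\big].
\]
\end{lemma}

\begin{proof}
Let $w_\sigma=\pi_B(\cK_\sigma)/\pi_B(\{\emptyset\})>0$ and $\nu_\sigma=\pi_B(\cdot\,|\,\cK_\sigma)$. Choose $\Lambda$ such that $\Lambda^\circ$ contains both cubes and the support of $F$. Then $F_\tau$ differs from the Neumann field of the added charge by an element of $\cT_\Lambda$. By \eqref{eq:DLR}, adding the two clusters therefore adds $F_\tau^\parallel$ to $E$ and multiplies the Boltzmann weight by $\exp(-\beta\langle E,F_\tau\rangle-\frac\beta2\|F_\tau^\parallel\|^2)$. Adding $F_\tau^\perp$ to $W$ produces the Cameron--Martin factor $\exp(-\beta W(F_\tau)-\frac\beta2\|F_\tau^\perp\|^2)$. Hence
\[
\P(T^\sigma G)=w_+w_-\iint\E\Big[\1_G\,e^{-\beta\cE(F_\tau)-\frac\beta2\|F_\tau\|^2}\Big]\nu_\sigma(\mathrm d\zeta)\,\nu_{-\sigma}(\mathrm d\zeta').
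\]
On $G$ we have $\cE(F_\tau)\le\sigma\cE(F)+2b'$, and \eqref{eq:F} gives $\|F_\tau\|^2\le\|F\|^2+C$. It remains to sum over $\sigma$.
\end{proof}

\section{Analysis of the dielectric tensor}\label{sec:tensor}

\subsection{Convergence of the polarizability: proof of Theorem~\ref{thm:A}}

Fix a unit vector $e$. We first show that every box satisfies
\begin{equation}\label{eq:upper}
e\cdot\E V_\Lambda\,e\le|\Lambda|/\beta .
\end{equation}
Let $F$ be smooth, compactly supported and divergence-free. Then $\cE(F)=W(F)$ has variance $\|F\|^2/\beta$. Let $\cC$ be a family of disjoint translates of $\Lambda$ on which $F=e$. The variable $\cE(F)-\sum_{c\in\cC}e\cdot A_c$ is $\cG_\cC$-measurable, so conditional independence gives
\begin{equation}\label{eq:compare}
|\cC|\;e\cdot\E V_\Lambda\,e\le\|F\|^2/\beta .
\end{equation}
To choose $F$, use orthonormal coordinates in which $e$ is the first basis vector. Given $\delta>0$, take $\chi,g\in C_c^\infty(\R)$ such that $\chi=g'=1$ on $[0,1]$ and $\int\chi^2,\int(g')^2\le1+\delta$. Put $s(x)=g(x_2)\prod_{j\ne2}\chi(x_j/t)$ and $F=(\partial_2s,-\partial_1s,0,\dots,0)$. Then $F=e$ on a parallelepiped of volume $t^{d-1}$, while
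\[
\|F\|^2\le(1+\delta)^dt^{d-1}+C_\delta t^{d-3}.
\]
After a large dilation of $F$, translates of $\Lambda$ fill an arbitrarily large fraction of the parallelepiped. Letting $t\to\infty$ and then $\delta\to0$ in \eqref{eq:compare} proves \eqref{eq:upper}.

Next let $R$ be a box and let $\cC$ be a family of disjoint boxes in $R$. Since $\cG_R\subset\cG_\cC$ and $A_R-\sum_cA_c$ is $\cG_\cC$-measurable, \eqref{eq:m} gives $V_R\ge\sum_{c\in\cC}\E[V_c|\cG_R]$. We apply this to the boxes of a periodic tiling by translates of $\Lambda$ that lie in $R$, and average over the position of the tiling. This yields
\[
\frac{V_R}{|R|}\ \ge\ \E\bigg[\frac1{|R|}\int_{\{x:\,x+\Lambda\subset R\}}\frac{V_{x+\Lambda}}{|\Lambda|}\dd x\ \bigg|\ \cG_R\bigg].
\]
By the mean ergodic theorem, the right-hand side tends to $\E V_\Lambda/|\Lambda|$ in $L^1$ as the shortest side of $R$ tends to infinity.

Set $v(e)=\sup_\Lambda e\cdot\E V_\Lambda e/|\Lambda|$. We have shown that the negative part of $e\cdot V_Re/|R|-v(e)$ tends to zero in $L^1$. Its mean is at most zero, so the variable itself tends to zero in $L^1$. By polarization, $V_R/|R|$ converges in $L^1$ to a symmetric matrix $\cV$ with $e\cdot\cV e=v(e)$. Lemma~\ref{lem:vacancy} and \eqref{eq:upper} give $0<\cV\le\beta^{-1}\Id$. The theorem follows with
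\[
\Upsilon=\Id-\beta\cV .\tag*{$\square$}
\]

\subsection{Estimates for cells}\label{sec:cells}

Fix $\ell>2b+2$ and an integer $K$. A \emph{cell} is a cube $c=\ell j+(0,\ell)^d$ with $j\in\Z^d$. To work with bounded variables, we freeze the crowded cells. Let $\tG_c$ be obtained from $\cG_c$ by revealing whether $N_c\le K$, and by revealing $\omega^c$ if $N_c>K$. For a finite family $\cC$ of cells, let $\tG_\cC$ be obtained from $\cG_\cC$ by doing this in each $c\in\cC$. The cells remain conditionally independent. Define
\[
\tV_c=\Cov(D_c|\tG_c),\qquad\widetilde m_c=\E[A_c|\tG_c]=A_c+D_c-\E[D_c|\tG_c],\qquad\eps=\E\big\|\tV_c/|c|-\cV\big\| .
\]
Both $\tV_c$ and $D_c-\E[D_c|\tG_c]$ are bounded by $C_*$.

As $K\to\infty$ we have $\tV_c\to V_c$ almost surely, and $\E\tV_c\le\E V_c$. Fatou's and Scheff\'e's lemmas give convergence in $L^1$. By Theorem~\ref{thm:A}, \emph{we can therefore make $\eps$ as small as we wish by choosing first $\ell$ and then $K$ large.} We always take $\eps\le1$.

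For a smooth field $F$, let $F_c$ be its mean over $c$, and write $[F]_c=\sup_c|F|$ and $[\nabla F]_c=\sup_c|\nabla F|$. If $\xi$ has at most $K$ particles in $c^\circ$, then $|\cN_c\rho_\xi|\le C_*$. Together with \eqref{eq:intN}, this gives
\begin{equation}\label{eq:expansion}
\langle F,\cN_c\rho_\xi\rangle=O_*([F]_c),\qquad\langle F,\cN_c\rho_\xi\rangle=-F_c\cdot\int(x-x_c)\rho_\xi+O_*([\nabla F]_c).
\end{equation}
Thus the variable $Z_c(F)=\langle F,\cN_c\rho^c\rangle-\E[\langle F,\cN_c\rho^c\rangle|\tG_c]$ satisfies
\begin{equation}\label{eq:Z}
|Z_c(F)|\le C_*[F]_c,\qquad\Var(Z_c(F)|\tG_c)=F_c\cdot\tV_cF_c+O_*([F]_c[\nabla F]_c).
\end{equation}
We also recall that a centered variable with $|Z|\le a$ satisfies
\begin{equation}\label{eq:taylor}
\log\E e^Z\ge\tfrac12\Var Z-Ca^3,\qquad\big|\E e^{iZ}-e^{-\frac12\Var Z}\big|\le Ca^3 .
\end{equation}
For $a\le1$ this is Taylor's formula, and for $a\ge1$ both bounds are trivial.

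The first lemma measures how much the polarization of the cells lowers the cost of a field.

\begin{lemma}\label{lem:dressing}
For every smooth compactly supported $F$ and every finite family $\cC$ of cells,
\[
\log\E\big[\cosh(\beta\cE(F))\,\big|\,\tG_\cC\big]\ge\sum_{c\in\cC}\Big(\frac{\beta^2}2F_c\cdot\tV_cF_c-C_*[F]_c^3-C_*[F]_c[\nabla F]_c\Big).
\]
\end{lemma}

\begin{proof}
Let $t_c$ be the projection of $F\1_c$ onto $\cT_c$. Then
\begin{equation}\label{eq:decomp}
\cE(F)=\E[\cE(F)|\tG_\cC]+\sum_{c\in\cC}\big(Z_c(F)+\cE(t_c)\big),
\end{equation}
and the terms of the sum are conditionally independent and centered. The Gaussian terms $\cE(t_c)$ can only increase exponential moments. Apply \eqref{eq:Z} and \eqref{eq:taylor} to $\pm\beta Z_c(F)$, and use $\cosh\ge1$ for the conditional mean.
\end{proof}

The second lemma introduces the observable which detects charges. For a box $R$ tiled by cells, put
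\[
M_R=\sum_{c\subset R}\widetilde m_c,\qquad\Delta_R=M_R-m_R .
\]

\begin{lemma}\label{lem:detector}
Let $R$ be tiled by cells.
\begin{enumerate}
\item We have $\E|\Delta_R|^2\le d\,\eps|R|$.
\item Let $F$ satisfy \eqref{eq:F}. On $H_x\cap H_y$, for every $\tau=(\sigma,\zeta,\zeta')$,
\[
\Big|M_R\circ T_\tau-M_R-\sigma\Upsilon\int_RF\Big|\le\Theta_R(F),
\]
where
\[
\Theta_R(F)=\beta\sum_{c\subset R}\big\|\tV_c/|c|-\cV\big\|\int_c|F|+C_*\Big(1+\sum_{c\subset R}\big([F]_c^2+[\nabla F]_c\big)\Big).
\]
The first term of $\Theta_R(F)$ has mean $\beta\eps\int_R|F|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cC$ be the family of cells in $R$. Then $M_R=\E[A_R|\tG_\cC]$ and $\cG_R\subset\tG_\cC$. By orthogonality and the last assertion of Theorem~\ref{thm:A},
\[
\E|\Delta_R|^2=\tr\E V_R-\sum_{c\in\cC}\tr\E\tV_c\le|R|\tr\big(\cV-\E\tV_c/|c|\big)\le d\,\eps|R| .
\]

For the second claim, first consider a cell that meets $x+B$ or $y+B$. There are at most $2^{d+1}$ of these. In such a cell $\widetilde m_c-A_c$ is bounded by $C_*$ before and after the insertion, and $A_c$ changes by at most $C_*$. These cells contribute $O_*(1)$, as does the integral of $F$ over them.

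In any other cell, $T_\tau$ leaves the particles unchanged and adds $\sigma F$ to the field. So $A_c$ increases by $\sigma|c|F_c$, and the weight \eqref{eq:local} is multiplied by $\exp(-\sigma\beta\langle F,\cN_c\rho_\xi\rangle)$. Suppose that $N_c\le K$, and switch on this tilt linearly. The first derivative of $\E[D_c|\tG_c]$ at zero is a covariance, which equals $\sigma\beta\tV_cF_c+O_*([\nabla F]_c)$ by \eqref{eq:expansion}. The second derivative is a third cumulant of bounded variables, and it is $O_*([F]_c^2)$ along the whole interpolation. Hence
\[
\widetilde m_c\circ T_\tau-\widetilde m_c=\sigma\big(|c|\,\Id-\beta\tV_c\big)F_c+O_*\big([F]_c^2+[\nabla F]_c\big).
\]
This also holds if $N_c>K$, since then $\widetilde m_c=A_c$ and $\tV_c=0$. We conclude by summing over the cells and writing $|c|\,\Id-\beta\tV_c=|c|\Upsilon-\beta(\tV_c-|c|\cV)$.
\end{proof}

\section{Absence of a dielectric phase and screening}\label{sec:proofs}

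The fields that we insert are built from two kinds of pieces. For $1\le s\le t$, let $J_{s,t}$ be the radial field with divergence $\eta_s-\eta_t$. By Gauss's law it vanishes for $|v|\ge t$, and
\begin{equation}\label{eq:radial}
|J_{s,t}(v)|\le C(s+|v|)^{1-d},\qquad|\nabla J_{s,t}(v)|\le C(s+|v|)^{-d}.
\end{equation}
The transport field
\[
J_t^{x\to y}(v)=(y-x)\int_0^1\eta_t\big(v-x-\theta(y-x)\big)\dd\theta
\]
has divergence $\eta_t(\cdot-x)-\eta_t(\cdot-y)$. It is supported within distance $t$ of the segment $[x,y]$, and
\begin{equation}\label{eq:transport}
|J_t^{x\to y}|\le Ct^{1-d},\qquad|\nabla J_t^{x\to y}|\le Ct^{-d}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:B} in the case $d\ge3$}

Suppose that $\kappa=|\Upsilon e|>0$ for some coordinate vector $e$. Applying \eqref{eq:recurrence} to the events $H_x$ at widely spaced points on the axis, we find arbitrarily large $r$ such that $\P(H_0\cap H_{re})\ge p^2/2$. For such an $r$, put $x=0$, $y=re$, $t=r^{1/(d-1)}$ and
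\[
F=J_{1,t}+J_t^{0\to y}-J_{1,t}(\cdot-y).
\]
This field satisfies \eqref{eq:F}, and $\int F=re$. Its transport part has size $O(1/r)$ and lives on a set of volume $O(rt^{d-1})=O(r^2)$. Since $d\ge3$, the bounds \eqref{eq:radial} and \eqref{eq:transport} give
\[
\|F\|^2\le C,\qquad\int|F|\le Cr,\qquad\sum_c\big([F]_c^2+[\nabla F]_c\big)\le C_*(1+\log t+r/t)=o(r).
\]

Let $R$ be the smallest box tiled by cells which contains all points within sup-distance $t+b+2$ of $[0,y]$. For large $r$ we have $|R|\le Cr^2$. Lemma~\ref{lem:detector} therefore gives
\begin{equation}\label{eq:d3}
\E|\Delta_R|^2\le C\eps r^2,\qquad\E\,\Theta_R(F)\le C\eps r+o(r).
\end{equation}
If $\eps$ is small and $r$ is large, it follows that the event
\[
G=H_0\cap H_y\cap\{|\Delta_R|+\Theta_R(F)\le\kappa r/2\}
\]
has probability at least $p^2/4$.

Every $T_\tau$ is a modification in $R$, so it preserves $m_R$. By Lemma~\ref{lem:detector}, it changes $\Delta_R$ by $\sigma r\Upsilon e$, up to an error of at most $\Theta_R(F)$. Thus $|\Delta_R|\ge\kappa r/2$ on $T^+G$ and on $T^-G$. Lemma~\ref{lem:insertion}, \eqref{eq:d3} and Chebyshev's inequality now give
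\[
c_0e^{-C}\,\frac{p^2}4\ \le\ \P(T^+G)+\P(T^-G)\ \le\ 2\,\P\big(|\Delta_R|\ge\kappa r/2\big)\ \le\ \frac{C\eps}{\kappa^2}.
\]
None of the constants depends on $\ell$ or $K$. This is a contradiction for small $\eps$, and so $\Upsilon=0$.\qed

\subsection{Proof of Theorem~\ref{thm:B} in the case $d=2$}\label{sec:d2}

We may assume that $k=\rank\Upsilon$ is $1$ or $2$. If $k=2$, let $\Sigma=\R^2$. If $k=1$, let $\Sigma$ be a coordinate axis which is not the kernel of $\Upsilon$. In both cases there is $\kappa>0$ such that
\begin{equation}\label{eq:kappa}
|\Upsilon v|\ge\kappa|v|\qquad\text{for }v\in\Sigma .
\end{equation}
We first fix a multiple $M$ of $8$ with $M\ge8/p$. We then choose $\ell$ and $K$ so that $\eps$ is small in terms of $M$. Finally, we let an integer $n$ tend to infinity.

\medskip\noindent\emph{Step 1: the positions.}
Put $r_j=\ell M^j$, and define the set of digits
\[
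I=\{2i:\ i\in\Z^2\cap\Sigma,\ |i|_\infty\le M/8\},\qquad(M/4)^k\le|I|\le M^2 .
\]
We build a tree whose root, at level $n$, is the origin. The children of a point $v$ at level $j\ge1$ are the points $v+r_{j-1}i$, $i\in I$, at level $j-1$. For a leaf $x$, that is, a point at level $0$, let $x_j$ be its ancestor at level $j$. We call $(x_{j-1}-x_j)/r_{j-1}$ the $j$th digit of $x$. Note that $|x-x_j|_\infty\le r_j/3$.

For $j\ge1$ the square $R_j(x)=x_j+(-r_j/2,r_j/2)^2$ is tiled by cells, and $x+B\subset R_j(x)^\circ$. These squares increase with $j$, and the squares of two siblings at level $j$ are at distance at least $r_j$. Two distinct leaves $x,x'$ \emph{split at level $j$} if $j$ is the smallest index with $x_j=x'_j$. Their $j$th digits are then different, and
\begin{equation}\label{eq:split}
x-x'\in\Sigma,\qquad|x-x'|\ge2r_{j-1}-\tfrac23r_{j-1}\ge r_{j-1}.
\end{equation}

For each child of the root, consider the average of $\1_{H_x}$ over the leaves below it. By \eqref{eq:recurrence}, there are two distinct children whose sets of leaves $\mathcal X$ and $\mathcal Y$ satisfy
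\begin{equation}\label{eq:pairs}
\sum_{x\in\mathcal X,\,y\in\mathcal Y}\P(H_x\cap H_y)\ge\frac{p^2}2|I|^{2(n-1)} .
\end{equation}
From now on $x\in\mathcal X$ and $y\in\mathcal Y$.

\medskip\noindent\emph{Step 2: the fields.}
Let $s_0=1$ and $s_j=r_j/8$ for $j\ge1$. Define
\[
F_x^j=J_{s_{j-1},s_j}(\cdot-x_{j-1})+J_{s_j}^{x_{j-1}\to x_j},\qquad F=F_{x,y}=\sum_{j=1}^n\big(F_x^j-F_y^j\big).
\]
The field $F_x^j$ has compact support in $R_j(x)$, and its divergence is $\eta_{s_{j-1}}(\cdot-x_{j-1})-\eta_{s_j}(\cdot-x_j)$. So the divergence of $F$ telescopes to $\eta(\cdot-x)-\eta(\cdot-y)$.

By \eqref{eq:radial} and \eqref{eq:transport}, $|F_x^j(v)|\le C(s_{j-1}+|v-x|)^{-1}$. Its gradient obeys the same bound with exponent $-2$, and both vanish unless $|v-x|\le Cs_j$. The scales $s_j$ grow at least geometrically with ratio $8$, so summing over $j$ gives
\begin{equation}\label{eq:Fbounds}
|F(v)|\le\frac C{1+\delta(v)},\qquad|\nabla F(v)|\le\frac C{(1+\delta(v))^2},\qquad\delta(v)=\min(|v-x|,|v-y|).
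\end{equation}
In particular \eqref{eq:F} holds, and $\|F\|^2\le Cn\log M+C_*$. We claim more precisely that
\begin{equation}\label{eq:energy}
\int F\cdot\Upsilon F\le\frac{\tr\Upsilon}{2\pi}\,n\log M+Cn+C_* .
\end{equation}

Gauss's law gives $|J_{s,t}(v)|\le1/(2\pi|v|)$. Averaging over the angle, and using \eqref{eq:radial} for $|v|\le s$, we obtain
\[
\int J_{s,t}\cdot\Upsilon J_{s,t}=\frac{\tr\Upsilon}2\|J_{s,t}\|^2\le\frac{\tr\Upsilon}{4\pi}\log\frac ts+C .
\]
Summed over the $2n$ radial pieces, these terms are bounded by the right-hand side of \eqref{eq:energy}. It remains to bound the other products of two pieces. A piece of level $j$ has $L^1$ norm at most $Cs_j$ and supremum at most $C/s_{j-1}$, and a transport piece has supremum at most $C/s_j$. Thus pieces of levels $i<j$ contribute at most $Cs_i/s_{j-1}$, and these contributions sum to at most $Cn$. Two pieces of the same level contribute at most $C$ if one of them is a transport piece. Finally, the radial pieces of $x$ and $y$ at level $j$ have disjoint supports if $j<n$, and they contribute at most $C_*$ if $j=n$. This proves \eqref{eq:energy}.

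\medskip\noindent\emph{Step 3: the good events.}
Call a level $1\le j\le n-1$ \emph{good} for the pair $(x,y)$ if
\[
|\Delta_R|+\Theta_R(F_{x,y})\le\kappa\,r_{j-1}/3\qquad\text{for both }R=R_j(x)\text{ and }R=R_j(y),
\]
and \emph{bad} otherwise. For these squares, \eqref{eq:Fbounds} gives $\int_R|F|\le Cr_j$ and $\sum_{c\subset R}([F]_c^2+[\nabla F]_c)\le C_*j$. By Lemma~\ref{lem:detector} and Markov's inequality, level $j$ is bad with probability at most $CM\sqrt\eps+C_*jM^{-j}$. Hence the expected number of bad levels is at most $CM\sqrt\eps\,n+C_*$. We also have
\[
\E\sum_c\big\|\tV_c-|c|\cV\big\|\,|F_c|^2\le\eps\|F\|^2\le C\eps\,n\log M+C_* .
\]

Let $G_{x,y}$ be the event that $H_x\cap H_y$ occurs, at most $n/\log M$ levels are bad, and $\sum_c\|\tV_c-|c|\cV\|\,|F_c|^2\le n$. We remove from it the null sets of Remark~\ref{rem:versions}. If $\eps$ is small in terms of $M$ and $n$ is large, Markov's inequality gives $\P(G_{x,y})\ge\P(H_x\cap H_y)-p^2/4$ for all pairs. By \eqref{eq:pairs},
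\begin{equation}\label{eq:many}
\sum_{x,y}\P(G_{x,y})\ge\frac{p^2}4\,(M/4)^{2k(n-1)} .
\end{equation}

\medskip\noindent\emph{Step 4: the cost of an insertion.}
Let $\cC$ consist of the cells in $R_n(x)$ that meet neither $x+B$ nor $y+B$. The events $H_x,H_y$, the variables $\tV_c$ and $\widetilde m_c$ for every cell $c$, and the variables $m_R$ for every box $R$ tiled by cells are all $\tG_\cC$-measurable. Hence so is $G_{x,y}$.

By \eqref{eq:Fbounds}, the sums over all cells of $[F]_c^3$, $[F]_c[\nabla F]_c$ and $[\nabla F]_c^2$ are at most $C_*$. On $G_{x,y}$, Lemma~\ref{lem:dressing} therefore gives
\[
\log\E\big[\cosh(\beta\cE(F))\,\big|\,\tG_\cC\big]\ge\frac{\beta^2}2\int F\cdot\cV F-\frac{\beta^2}2n-C_* .
\]
Write $T^\sigma_{x,y}$ for the insertion associated with $x$, $y$ and $F_{x,y}$. We combine the last bound with Lemma~\ref{lem:insertion}, the identity $\Upsilon=\Id-\beta\cV$ and \eqref{eq:energy}. The result is
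\begin{equation}\label{eq:cost}
\sum_{\sigma=\pm}\P\big(T^\sigma_{x,y}G_{x,y}\big)\ge c_*\,e^{-Cn}\,M^{-n\beta\tr\Upsilon/4\pi}\ \P(G_{x,y}).
\end{equation}

\medskip\noindent\emph{Step 5: the images have small overlap.}
Fix $\sigma$ and a state $\mathfrak s=(\omega,\cE)$. Suppose that $\mathfrak s$ is obtained from $\mathfrak s_1\in G_{x,y}$ by an insertion at $(x,y)$, and also from $\mathfrak s_2\in G_{x',y'}$ by an insertion at $(x',y')$, both with sign $\sigma$. Suppose that $x\ne x'$ and that these leaves split at level $j$, so that $j\le n-1$. We claim that $j$ is bad for $(x,y)$ in $\mathfrak s_1$ or bad for $(x',y')$ in $\mathfrak s_2$.

Put $R=R_j(x)=R_j(x')$. The terms of $F_{x,y}-F_{x',y'}$ that come from $y$ and $y'$ cancel at level $n$. Their remaining terms are supported in $R_{n-1}(y)$, at positive distance from $R$. In a neighborhood of $\overline R$ we thus have
\[
F_{x,y}-F_{x',y'}=\sum_{i\le j}\big(F_x^i-F_{x'}^i\big).
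\]
The right-hand side has compact support in $R$ and divergence $\eta(\cdot-x)-\eta(\cdot-x')$, so its integral is $x'-x$. The clusters at $x$ and $x'$ lie in $R^\circ$. Consequently, near $\overline R$ the states $\mathfrak s_1$ and $\mathfrak s_2$ differ by a modification in $R$, and $m_R(\mathfrak s_1)=m_R(\mathfrak s_2)$.

If $j$ were good in both states, Lemma~\ref{lem:detector} would give
\[
\Big|M_R(\mathfrak s)-m_R(\mathfrak s_1)-\sigma\Upsilon\int_RF_{x,y}\Big|\le\frac{\kappa r_{j-1}}3,\qquad
\Big|M_R(\mathfrak s)-m_R(\mathfrak s_2)-\sigma\Upsilon\int_RF_{x',y'}\Big|\le\frac{\kappa r_{j-1}}3 .
\]
Subtracting, we would get $|\Upsilon(x-x')|\le\frac23\kappa r_{j-1}$, which contradicts \eqref{eq:kappa} and \eqref{eq:split}. This proves the claim. The same argument applies if $y\ne y'$.

Now attach a label to each pair $(x,y)$ with $\mathfrak s\in T^\sigma_{x,y}G_{x,y}$. The label consists of the set of bad levels in the preimage, together with the digits of $x$ and $y$ at those levels. If two different pairs had the same label, then $x,x'$ or $y,y'$ would split at a level that is good for both, contrary to the claim. So the number of such pairs is at most the number of labels, which is at most $2^n|I|^{2n/\log M}\le(2e^4)^n$. Integrating over $\mathfrak s$ gives
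\begin{equation}\label{eq:overlap}
\sum_{\sigma=\pm}\sum_{x,y}\P\big(T^\sigma_{x,y}G_{x,y}\big)\le2\,(2e^4)^n .
\end{equation}

\medskip\noindent\emph{Step 6: conclusion.}
Combine \eqref{eq:many}, \eqref{eq:cost} and \eqref{eq:overlap}, take $n$th roots, and let $n\to\infty$. The constant $c_*$ disappears, and we are left with
\[
M^{2k-\beta\tr\Upsilon/4\pi}\le C,
\]
where $C$ does not depend on $M$. Letting $M\to\infty$ gives $\beta\tr\Upsilon\ge8\pi k$. The eigenvalues of $\Upsilon$ are less than $1$ by Theorem~\ref{thm:A}, so $\tr\Upsilon<k$. Hence $\Upsilon\ne0$ is possible only if $\beta>8\pi$.\qed

\subsection{Proof of Theorem~\ref{thm:C}}

It suffices to prove each statement along a further subsequence of an arbitrary subsequence. By Proposition~\ref{prop:limit} we may thus assume that $\P_{L_n}$ converges to a Gibbs state $\P$. By Theorems~\ref{thm:A} and~\ref{thm:B}, $V_\Lambda/|\Lambda|\to\beta^{-1}\Id$ in $L^1$ in almost every ergodic component of $\P$. By \eqref{eq:upper} and dominated convergence, the same holds under $\P$. Given $\eps>0$, we can therefore choose $\ell$ and $K$ as in Section~\ref{sec:cells} so that
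\begin{equation}\label{eq:torus}
\E\big\|\tV_c/|c|-\beta^{-1}\Id\big\|<\eps .
\end{equation}
The variable $\tV_c$ is bounded and converges in law by Proposition~\ref{prop:limit}. So \eqref{eq:torus} also holds under $\P_{L_n}$ for large $n$, and by translation invariance it holds for every cube of side $\ell$.

Write $F=-\nabla\vp_n$, $X=X(\vp_n)=\cE(F)$, $\cD=\cD(\vp_n)$ and $\cR=\cR(\vp_n)$. Place a grid $\cC$ of $\lfloor L_n/\ell\rfloor^d$ cells on the torus. By averaging over its position, we can arrange that the uncovered region contributes at most $d\ell\cD/L_n$ to $\cD$. Since the sequence is slowly varying,
\[
\sum_c\big([F]_c^3+[\nabla F]_c^2\big)\le C_*\cR=o(\cD),\qquad\sum_c[F]_c^2\le C_*\cD,\qquad\sum_c|c|\,|F_c|^2=(1+o(1))\cD .
\]
As $F$ is a gradient, the projections $t_c$ in \eqref{eq:decomp} vanish. Thus $X=Y_n+\sum_cZ_c(F)$, where $Y_n=\E_{L_n}[X|\tG_\cC]$. By \eqref{eq:Z}, \eqref{eq:torus} and the Cauchy--Schwarz inequality, the conditional variance $s^2=\Var_{L_n}(X|\tG_\cC)$ satisfies
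\begin{equation}\label{eq:s2}
\E_{L_n}\big|s^2-\cD/\beta\big|\le(\eps+o(1))\,\cD .
\end{equation}

The first claim follows from $\Var_{L_n}X\ge\E_{L_n}s^2$, since $\eps$ is arbitrary. To obtain \eqref{eq:SL}, take $\vp_n(x)=\cos(k_n\cdot x)$. Then $\cD=\frac12|k_n|^2L_n^d$ and $\cR\le C|k_n|^3L_n^d$, while translation invariance gives $\Var_{L_n}X=\frac12L_n^dS_{L_n}(k_n)$.

For the second claim, note that $\E_{L_n}Y_n=\E_{L_n}X=0$ by neutrality and translation invariance. Jensen's inequality, conditional independence and \eqref{eq:taylor} give
\[
\log\E_{L_n}e^{-\beta X}\ge\E_{L_n}\log\E_{L_n}\big[e^{-\beta X}\big|\tG_\cC\big]\ge\frac{\beta^2}2\E_{L_n}s^2-C_*\cR .
\]
By \eqref{eq:s2}, this implies $\mathcal F_{L_n}(\vp_n)\le(\frac12\beta\eps+o(1))\cD$.

Finally, suppose that $\cD\to1$. The second bound in \eqref{eq:taylor} gives, for all real $t$,
\[
\big|\E_{L_n}e^{itX}-e^{-t^2/2\beta}\,\E_{L_n}e^{itY_n}\big|\le\frac{t^2}2\E_{L_n}\big|s^2-1/\beta\big|+C_*|t|^3\cR .
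\]
If we let $\eps$ tend to zero sufficiently slowly with $n$, the right-hand side tends to zero for every $t$. Along a subsequence on which $X$ converges in law, the characteristic functions of $Y_n$ then converge to a continuous function. By L\'evy's theorem $Y_n$ converges in law to some $Y$, and the third claim follows.\qed

\appendix
\section{The thermodynamic limit}\label{app:limit}

We extend configurations on $\T_L$ periodically. We use the vague topology for $\omega$ and the topology of $C^\infty_{\mathrm{loc}}$ for $E$. The compactness argument below is the standard entropy method; see \cite{GZ}.

\begin{proposition}\label{prop:limit}
\begin{enumerate}
\item The laws of $(\omega,E)$ under $\P_L$ are tight as $L\to\infty$, and every limit point is a Gibbs state.
\item Along a convergent sequence, the law of $\tV_c$ converges to its law in the limit state, for all fixed $\ell$ and $K$.
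\item Almost every ergodic component of a Gibbs state is a Gibbs state.
\end{enumerate}
\end{proposition}

\begin{proof}
The empty configuration shows that the partition function is at least $e^{-z(\cA)L^d}$. Hence the relative entropy $\mathrm{Ent}$ of $\P_L$ with respect to $\pi$ satisfies
\[
\mathrm{Ent}+\frac\beta2\E_L\|E\|^2\le C_U\,\E_L|\omega|+CL^d .
\]
The entropy inequality gives $(C_U+1)\E_L|\omega|\le\mathrm{Ent}+CL^d$. Together these show that $\mathrm{Ent}$, $\E_L|\omega|$ and $\E_L\|E\|^2$ are all $O(L^d)$.

By superadditivity of relative entropy and translation invariance, the restrictions of $\omega$ to a fixed box have bounded entropy. Their densities with respect to $\pi$ are therefore uniformly integrable. Since $\Delta E=\nabla\rho_\omega$, interior elliptic estimates show that $E$ is tight. Any limit point is translation invariant, and it has finite density and finite $\E|E(0)|^2$ by Fatou's lemma.

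To pass to the limit in functions that are only measurable in $\omega$, we use the following observation. Suppose that $(\omega,v)$ converges in law under $\P_{L_n}$, where $v$ takes values in a Polish space. Let $f_n,f$ be uniformly bounded measurable functions which depend on $\omega$ only in a fixed box, and suppose that $f_n(\omega,v_n)\to f(\omega,v)$ whenever $v_n\to v$. Then $\E_{L_n}f_n\to\E f$. Indeed, tightness lets us restrict $v$ to a compact set. By the theorems of Egorov and Lusin, there is then a compact set of local configurations, of $\pi$-measure close to $1$, on which the convergence is uniform and $f$ is jointly continuous. Its complement has uniformly small probability by uniform integrability.

Let $g$ be a bounded continuous local function. We apply the observation with $v=E$, $f=\Gamma_\Lambda g$ and $f_n=\Gamma_\Lambda^{L_n}g$, where $\Gamma_\Lambda^L$ is the periodic kernel. The field of a fixed smooth neutral charge on $\T_L$ converges locally smoothly to its field in $\R^d$, and the energies converge as well. By (A3), the weight in \eqref{eq:DLR} is at most exponential in $|\xi|$, locally uniformly in $E$. So the hypothesis on $f_n$ follows from dominated convergence. The set on which the kernels are undefined depends only on $\omega\cap\Lambda$. It is null under every $\P_{L_n}$ and hence in the limit, and we put $f_n=f=0$ there. We conclude that $\E\,\Gamma_\Lambda g=\E g$, which proves the first claim.

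For the second claim take $v=h_c$, as defined in Remark~\ref{rem:versions}. The variable $\tV_c$ is a bounded function of $(\omega\cap c,h_c)$ which is continuous in $h_c$. The function $h_c$ is the sum of a continuous linear image of $E$ and an independent Gaussian harmonic function. The covariance of the latter is $\beta^{-1}\langle(\cN_c\varrho)^\perp,\cN_c\varrho'\rangle$, which converges to its value in $\R^d$. Harmonic functions with locally bounded variances are tight, so $(\omega,h_c)$ converges in law and the observation applies.

Finally, the ergodic component of a sample is determined by the limits of the spatial averages of countably many bounded, uniformly continuous local functions. These limits are unaffected by changing finitely many particles and adding to $E$ a field whose derivatives of all orders $\ge0$ vanish at infinity. So $\Gamma_\Lambda$ preserves the component. It follows that almost every component is invariant under $\Gamma_\Lambda$ for a sequence of boxes exhausting $\R^d$, and then for all boxes by consistency of the kernels. The two moment conditions clearly hold in almost every component.
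\end{proof}

\end{document}
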